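# Ampleness without curvature: cotangent bundles, globally generated bundles and symmetric powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge2$ there are simply connected projective manifolds with ample cotangent bundle and no Hermitian metric of nonpositive bisectional curvature. There are also such manifolds with no Kähler metric of nonpositive holomorphic sectional curvature. On every projective manifold of dimension at least two, Griffiths' conjecture fails even for globally generated bundles, and even after passing to symmetric powers of bounded order. The parabolic Griffiths conjecture of Biswas and Pingali fails as a consequence.

## 1. Introduction

Griffiths [Gr] conjectured that every ample vector bundle has a Griffiths positive Hermitian metric. Biswas and Pingali [BP] formulated a parabolic version and proved it on curves for parabolic bundles arising from good Kawamata covers.

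### Previous results

The conjecture holds on curves [Um, CF], and for tangent bundles by Mori's theorem [Mr]. If $E$ is ample, then $E\otimes\det E$ is Griffiths positive [Be, MT], and so is $S^jE$ for $j\gg0$.

Du and Xie [DX1] recently disproved the conjecture with a rank two bundle on an abelian surface. Liu and Wan [LW] found counterexamples on the Hirzebruch surfaces, which also answer Kobayashi's Finsler version negatively. Both constructions deform a sum of line bundles on a surface of Picard number at least two. The resulting bundles have no semipositive metric, so they are not globally generated.

These results leave open the case of most geometric interest, the negative counterpart of Mori's theorem: *does a manifold with ample cotangent bundle have a negatively curved metric?* A general complete intersection of dimension $n\le N/2$ and large degree in $\mathbb P^N$ has ample cotangent bundle [Xi, BD]. Mohsen [Mo] showed that some of them have negative bisectional curvature when $N\ge4n-1$. Du and Xie end [DX1] by raising the question of Griffiths positivity for these cotangent bundles. Demailly [De, §8] constructed a hyperbolic surface with no metric of negative holomorphic sectional curvature, but his obstruction also prevents the cotangent bundle from being ample.

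### New results

**Theorem A.** *Fix $n\ge2$, $c\ge1$, $d\ge1$, and put $N=n+c$. In the parameter space of smooth complete intersections of $c$ hypersurfaces of degree $d$ in $\mathbb P^N$, there are nonempty Euclidean open sets $U_1,U_2$ such that:*

1. *no $X\in U_1$ has a Hermitian metric of nonpositive holomorphic bisectional curvature;*
2. *no $X\in U_2$ has a Kähler metric of nonpositive holomorphic sectional curvature.*

*If $c\ge n$ and $d\ge N^{N^2}$, both sets contain manifolds with ample cotangent bundle.*

These manifolds are simply connected by the Lefschetz theorem. Since $U_1$ is open, neither a general nor a very general member of the family need have Griffiths positive cotangent bundle, however large the degree and codimension.

**Theorem B.** *Every projective manifold of dimension at least two carries an ample, globally generated vector bundle with no Griffiths positive metric.*

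Such a bundle is ample and has a Griffiths semipositive metric, and still has no Griffiths positive one.

**Theorem C.** *Let $X$ be a projective manifold of dimension $n\ge2$. Let $r\ge2$ if $n=2$, and $r\ge\max(n,4)$ otherwise. For every $k\ge1$ there is an ample bundle $E$ of rank $r$ on $X$ such that none of $E,S^2E,\dots,S^kE$ has a Griffiths semipositive metric. The same holds after pullback by any finite surjective morphism from a projective manifold.*

Thus curves are the only positive-dimensional projective manifolds on which Griffiths' conjecture holds. Moreover, the least $j$ for which $S^jE$ is Griffiths positive is unbounded already among ample rank two bundles on $\mathbb P^2$.

**Corollary D.** *The parabolic Griffiths conjecture of [BP] fails on every projective manifold of dimension at least two, even for parabolic bundles arising from good Kawamata covers.*

We do not decide whether an ample cotangent bundle implies the existence of a possibly non-Kähler metric of negative holomorphic sectional curvature.

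### Method and credit

From [DX1] we take the plan of intersecting a Euclidean open obstruction with the Zariski open ample locus. Our obstructions are different. For Theorems A and C we pass to degenerate limits of metrics and prove rigidity statements for the limits. For Theorem B semipositive metrics exist, so no strict inequality is available. Instead we deform an exact solution of an adjoint equation. The use of the adjoint Levi operator follows [DX1, DX2].

We also use Terasoma's description of Fermat complete intersections [Te], a construction of Gieseker [Gi], and Nagata's device of a non-torsion normal bundle [Na].

## 2. Plurisubharmonic forms

Manifolds are connected, metrics are smooth, and curvature means Chern curvature. We write psh for plurisubharmonic. We use the following standard facts.

- A metric on $E$ is Griffiths semipositive if and only if the squared dual norm is psh on the total space of $E^*$. It is Griffiths positive if and only if this function is strictly psh off the zero section.
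- A metric on $X$ has nonpositive bisectional curvature if and only if its squared norm is psh on $TX$.
- Ampleness is Zariski open in families of vector bundles [La, Theorem 1.2.17].

**Definition.** A *psh form of degree $j\ge1$* on a holomorphic vector bundle is a psh function $u\ge0$ on the total space whose restriction to each fibre is a polynomial of bidegree $(j,j)$ in $(w,\bar w)$.

The coefficients of $u$ are locally bounded but need not be continuous. A semipositive metric on $S^jE$ gives the psh form $w\mapsto|w^j|^2$ of degree $j$ on $E^*$.

If $u\not\equiv0$, then $\log u$ is psh. Indeed, $e^{2j\operatorname{Re}f}u(z,w)=u(z,e^fw)$ is psh for every local holomorphic function $f(z,w)$, which is the usual criterion.

**Lemma 2.1.** *Let $B\subset\mathbb C^n$ be open, and let $u_\nu$ be psh forms of degree $j$ on $B\times\mathbb C^r$ with $u_\nu\le C|w|^{2j}$. A subsequence converges in $L^1_{\rm loc}$ to a psh form $u$ of degree $j$. Along it, $\limsup u_\nu(p_\nu)\le u(p)$ whenever $p_\nu\to p$.*

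*Proof.* The compactness theorem for psh functions [Hö, §3.2] gives a psh limit $u\ge0$. The last assertion follows from the sub-mean-value inequality on small balls.

It remains to see that $u$ is polynomial on every fibre. Convolve in the variable $z$ alone with a radial mollifier $\chi_\epsilon$. The functions $u_\nu*\chi_\epsilon$ are psh forms with bounded equicontinuous coefficients. Hence the psh function $u*\chi_\epsilon$ agrees with a continuous psh form almost everywhere, and therefore everywhere. As $\epsilon\downarrow0$ it decreases pointwise to $u$, and a pointwise limit of polynomials of bidegree $(j,j)$ is again one. ∎

We apply the lemma in families, using local product charts and trivializations. The local limits glue, because the transition maps converge and psh functions that agree almost everywhere are equal.

## 3. Bisectional curvature

Choose distinct $a_0,\dots,a_N\in\mathbb C$. For $1\le m<N$ put
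$$L_m=\{(P(a_0),\dots,P(a_N)):P\in\mathbb C[t],\ \deg P\le m\},$$
$$V_m=\{[x]\in\mathbb P^N:(x_0^d,\dots,x_N^d)\in L_m\}.$$
With $\lambda_j=\prod_{l\ne j}(a_j-a_l)^{-1}$, the equations of $V_m$ are
$$\sum_j\lambda_ja_j^ix_j^d=0\qquad(0\le i<N-m).$$
At most $m$ coordinates vanish at a point of $V_m$, so the Jacobian has a nonzero maximal minor of Vandermonde type. Thus $V_m$ is a smooth connected complete intersection of dimension $m$.

Put $X_0=V_n$ and $C=V_1$. Let $G$ be the finite group that acts on $C$ by multiplying coordinates by $d$-th roots of unity. Then $C/G=\mathbb P(L_1)\cong\mathbb P^1$.

Coordinatewise multiplication defines a morphism
$$\mu:C^n\to X_0.$$
It is surjective, because polynomials factor into linear factors and roots of unity can be absorbed in the first point. For $g\in G$, it is invariant under the involution
$$(y_1,y_2,y_3,\dots)\mapsto(g^{-1}y_2,\,gy_1,\,y_3,\dots).$$
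Differentiating at a fixed point $(y,gy,y_3,\dots)$ gives
$$d\mu(v,0,0,\dots)=d\mu(0,gv,0,\dots)\qquad(v\in T_yC).\tag{3.1}$$

**Proposition 3.1.** *If $n\ge2$, every psh form $u$ of degree one on $TX_0$ is zero.*

*Proof.* Fix $y_3,\dots,y_n$. The function $U(v,w)=u(d\mu(v,w,0,\dots,0))$ is psh on $TC\times TC$. For fixed $v$, the function $y\mapsto U(v,0_y)$ is subharmonic on the compact curve $C$, hence constant. The same holds with the factors exchanged. So
$$U(v,w)=\alpha(v)+\alpha'(w)+2\operatorname{Re}\beta_v(w).$$
Here $\beta_v(w)$ is the Hermitian product, with respect to $u$, of $d\mu(0,w,0,\dots)$ and $d\mu(v,0,0,\dots)$, taken linear in $w$. For fixed $v$ it is a $(1,0)$-form on $C$.

For real $t\ne0$, the function
$$w\mapsto\frac{U(tv,w)-t^2\alpha(v)}{|t|}=\frac{\alpha'(w)}{|t|}+2\operatorname{sgn}(t)\operatorname{Re}\beta_v(w)$$
is psh on $TC$. Let $t\to\pm\infty$. The convergence is locally uniform, so both $\pm\operatorname{Re}\beta_v$ are psh, and $\operatorname{Re}\beta_v$ is pluriharmonic. In coordinates it is $\operatorname{Re}(b(z)w)$, and pluriharmonicity gives $\partial b/\partial\bar z=0$. Thus $\beta_v$ is a holomorphic 1-form on $C$.

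By (3.1), $\beta_v(gv)=\alpha(v)$ for every $g\in G$. The invariant form $\sum_gg^*\beta_v$ descends to a holomorphic 1-form on $\mathbb P^1$, so it is zero. Evaluating it on $v$ gives $|G|\,\alpha(v)=0$.

By symmetry, $u$ vanishes on the image under $d\mu$ of each of the $n$ coordinate directions. These images span the tangent space at a general point of $X_0$. The null vectors of a semipositive Hermitian form are a linear subspace. So $u=0$ almost everywhere, and hence everywhere. ∎

*Proof of Theorem A(1).* Suppose that complete intersections $X_\nu\to X_0$ have metrics of nonpositive bisectional curvature. Scale their squared norms $u_\nu$ to have maximum $1$ on the Fubini–Study unit tangent bundle. By Lemma 2.1, a subsequence converges to a psh form of degree one on $TX_0$. Its value is at least $1$ at a limit of maximum points. This contradicts Proposition 3.1, so some neighbourhood of $X_0$ serves as $U_1$. ∎

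## 4. Holomorphic sectional curvature

If a Hermitian metric $h$ has nonpositive holomorphic sectional curvature, its pullback to any holomorphic curve has nonpositive curvature. So $\log|\gamma'|_h^2$ and $|\gamma'|^2_h$ are subharmonic for every nonconstant holomorphic disc $\gamma$.

**Lemma 4.1.** *If such a metric is defined on the ball $B_3\subset\mathbb C^n$, then*
$$\operatorname{tr}h(0)\le\frac{9n}{\operatorname{vol}B_1}\int_{B_2}\operatorname{tr}h.$$

*Proof.* Let $e$ be a coordinate vector and $a\in B_1$. Put $\gamma(\zeta)=\zeta e+\zeta^2a$. Since $|\gamma'|\le3$ on the closed unit disc,
$$|e|^2_{h(0)}\le\frac9{2\pi}\int_{|\zeta|=1}\operatorname{tr}h(\zeta e+\zeta^2a)\,|d\zeta|.$$
For $|\zeta|=1$, the map $a\mapsto\zeta e+\zeta^2a$ sends $B_1$ isometrically into $B_2$. Average over $a$ and sum over $e$. ∎

*Proof of Theorem A(2).* We first construct a smooth complete intersection with a linear section that is a union of lines. Let $\Lambda=\{x_0=\dots=x_{n-2}=0\}\cong\mathbb P^{c+1}$. Choose general linear forms $l_{is}$ in the remaining coordinates and general forms $G_{im}$ of degree $d-1$. Define $X_1$ by
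$$F_i=\prod_{s=1}^dl_{is}+\sum_{m=0}^{n-2}x_mG_{im}=0\qquad(1\le i\le c).$$
The curve $Z=X_1\cap\Lambda$ is a union of lines. It is smooth except at the finitely many nodes where $c+1$ of the $l_{is}$ vanish.

By Bertini's theorem $X_1$ is smooth off $\Lambda$. It is also smooth at the smooth points of $Z$. At a node, exactly one $dF_i$ vanishes on $T\Lambda$, and the others are independent on $T\Lambda$. That one equals $\sum_m G_{im}dx_m\ne0$. Hence $X_1$ is smooth.

Suppose that $X_\nu\to X_1$ have Kähler metrics $\omega_\nu$ of nonpositive holomorphic sectional curvature. Let $\omega_{FS}$ represent the hyperplane class, and normalize by $\int_{X_\nu}\omega_\nu\wedge\omega_{FS}^{n-1}=1$. Lemma 4.1, applied in finitely many product charts, gives
$$\omega_\nu\le K\omega_{FS}\tag{4.1}$$
with $K$ independent of $\nu$. Since $\omega_\nu$ is closed, the cycles $Z_\nu=X_\nu\cap\Lambda$ satisfy
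$$\int_{Z_\nu}\omega_\nu=1.\tag{4.2}$$

Away from the nodes, $Z_\nu$ converges smoothly to $Z$, and the squared norms of $\omega_\nu$ are psh forms on $TZ_\nu$. Pass to a limit by Lemma 2.1. In an affine coordinate on a line of $Z$, the limit is $\rho(\zeta)|d\zeta|^2$, where $\rho$ is subharmonic off a finite set and
$$0\le\rho\le K'(1+|\zeta|^2)^{-2}.$$
Then $\rho$ extends subharmonically to $\mathbb C$, and vanishes by the maximum principle.

So the $\omega_\nu$-area of $Z_\nu$ outside any fixed small balls around the nodes tends to zero. Since $\deg Z_\nu=\deg Z$, the Fubini–Study area of $Z_\nu$ inside these balls tends to that of $Z$, which can be made arbitrarily small. By (4.1), this contradicts (4.2). Some neighbourhood of $X_1$ therefore serves as $U_2$. ∎

Finally, Xie's theorem [Xi] says that for $c\ge N/2$ and $d\ge N^{N^2}$, the members with ample cotangent bundle form a nonempty Zariski open set. This set meets $U_1$ and $U_2$, which completes the proof of Theorem A.

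## 5. Globally generated bundles

Let $A$ be very ample on a projective manifold $X$ of dimension $n$. A linear map $\Psi:W\to H^0(X,A^d)^{\oplus p}$ defines an evaluation map $W\otimes\mathcal O_X\to(A^d)^{\oplus p}$. When this is surjective, let $F_\Psi$ be the dual of its kernel. It is a globally generated vector bundle.

**Lemma 5.1** (after Gieseker). *If $p\ge n$ and $p+n\le\dim W\le d+1$, then $F_\Psi$ is defined and ample for general $\Psi$.*

*Proof.* At a given point, surjectivity fails in codimension $\dim W-p+1>n$. So it holds everywhere for general $\Psi$.

Suppose that $(s_1,\dots,s_p)$ has a positive-dimensional zero set. Then some $s_i$ with $i\le n$ vanishes on a component of $\{s_1=\dots=s_{i-1}=0\}$. Each such component has positive dimension. Vanishing on it imposes at least $d+1$ conditions, because $A^d$ separates any $d+1$ points. So these tuples form a cone of codimension at least $d+1>\dim\mathbb P(W)$.

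For general $\Psi$, therefore, $\Psi(w)$ has finitely many zeros for every $w\ne0$. This says that the bundle of lines in $F_\Psi^*$ maps finitely to the space $\mathbb P(W)$ of lines in $W$. Hence $F_\Psi$ is ample. ∎

*Proof of Theorem B.* Fix a smooth surface $S\subset X$ with a Kähler form $\omega$. Take $p=n$ and $d=n(2n+2)$. A general subspace $V\subset H^0(X,A^d)$ of dimension $2n+2$ embeds $X$ and restricts injectively to $S$. Put $W=V\otimes\mathbb C^n$, and let $\Psi_0$ be the inclusion. By Lemma 5.1 it suffices to prove:

$$F_\Psi|_S\text{ has no Griffiths positive metric for any }\Psi\text{ near }\Psi_0.$$

**Step 1: an operator.** Let $M$ be the manifold of pairs $(x,\tau)$, with $\tau$ a line in $T_xS$. Put $H_\Psi=F_\Psi^*|_S\subset S\times W$. Define $K_\Psi\subset M\times W$ by
$$(K_\Psi)_{x,\tau}=\{w:\Psi(w)(x)=0,\ d(\Psi(w))_x|_\tau=0\}.$$
Since $V$ embeds $S$, these are kernels of surjective bundle maps for $\Psi$ near $\Psi_0$. So they are vector bundles varying smoothly with $\Psi$. We use the subscript $0$ for $\Psi_0$. Then
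$$(H_0)_x=V_x\otimes\mathbb C^n,\qquad (K_0)_{x,\tau}=V_{x,\tau}\otimes\mathbb C^n.$$
Here $V_x$ consists of the sections vanishing at $x$, and $V_{x,\tau}$ of those whose derivative also vanishes on $\tau$.

Let $g$ be a smooth Hermitian form on $H_\Psi$, of any signature, viewed as a function on the total space. For $w\in(K_\Psi)_{x,\tau}$ and a unit vector $v\in\tau$, the vector $(v,0)$ is tangent to $H_\Psi\subset S\times W$ at $(x,w)$. Set
$$(P_\Psi g)_{x,\tau}(w)=\operatorname{Levi}(g)_{(x,w)}(v,0).$$
In a local holomorphic frame of $H_\Psi$, let $w$ have coordinates $s$. The tangent vector becomes $(v,s')$, with $s'$ linear in $s$, and
$$P_\Psi g=s^\dagger g_{v\bar v}s+2\operatorname{Re}\big((s')^\dagger g_vs\big)+(s')^\dagger gs'.$$
So $P_\Psi g$ is a Hermitian form on $K_\Psi$, depending linearly on the 2-jet of $g$.

If $g$ is dual to a Griffiths positive metric, then $P_\Psi g$ is positive definite. It therefore suffices to find a positive definite form $\sigma_\Psi$ on $K_\Psi$ that is $L^2$-orthogonal to the image of $P_\Psi$.

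Identify $H_\Psi,K_\Psi$ with $H_0,K_0$ by orthogonal projection in $W$, and fix $L^2$ products given by the trace pairing. The formal adjoint $P_\Psi^*$ is integration along the fibres of $M\to S$ followed by a differential operator. Thus $\Delta_\Psi=P_\Psi^*P_\Psi$ is a formally self-adjoint differential operator of order four on $S$, varying smoothly with $\Psi$.

**Step 2: ellipticity.** At a real covector $\zeta\ne0$, the principal symbol of $\Delta_0$ is the quadratic form
$$g\mapsto\int_{\mathbb P(T_xS)}|\zeta^{1,0}(v)|^4\,\big\|g|_{(K_0)_{x,\tau}}\big\|^2\,d\tau,$$
for a smooth positive measure $d\tau$. If it vanishes at $g$, then by continuity $g$ vanishes on every $(K_0)_{x,\tau}$. As $\dim S=2$, every $\ell\in V_x$ lies in some $V_{x,\tau}$. Hence $g(\ell\otimes e)=0$ for all $\ell\in V_x$ and $e\in\mathbb C^n$. Polarizing in $\ell$ and in $e$ gives $g=0$. So $\Delta_\Psi$ is elliptic for $\Psi$ near $\Psi_0$.

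**Step 3: the kernel.** Constant Hermitian forms on $W$ restrict to a subspace $Q_\Psi\subset\ker P_\Psi$. Every $\ell\in V$ vanishes somewhere on $S$. By polarization, the restriction map is therefore injective for $\Psi_0$, and hence for nearby $\Psi$.

We claim that $\ker P_0=Q_0$. Suppose $P_0g=0$. For $\ell\ne0$ let $C_\ell\subset S$ be its zero curve. If $C_\ell$ is smooth, then $x\mapsto g_x(\ell\otimes e)$ is harmonic on this connected compact curve, hence constant. Approximating by smooth curves gives the same conclusion for every $\ell\ne0$. Call the constant $G(\ell,e)$, and put $G(0,e)=0$.

The function $G$ is Hermitian in $e$. Any two elements of $V$ have a common zero on $S$, so $G(\cdot,e)$ is Hermitian on every two-dimensional subspace of $V$. It thus satisfies the parallelogram law, so its polarization is biadditive. The polarization is sesquilinear on every plane, and hence on $V$.

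Being Hermitian in each variable, $G$ has the form $G(\ell,e)=q(\ell\otimes e)$ with
$$q\in\operatorname{Herm}(V)\otimes_{\mathbb R}\operatorname{Herm}(\mathbb C^n)=\operatorname{Herm}(W).$$
Polarization gives $g=q|_{H_0}$, proving the claim.

It follows that, for each Sobolev index $s\ge0$ and all $\Psi$ near $\Psi_0$,
$$\|g\|_{s+4}\le C_s\|\Delta_\Psi g\|_s\qquad\text{for }g\perp Q_\Psi.\tag{5.1}$$
Otherwise the uniform elliptic estimate and Rellich's lemma would give a nonzero limit lying in $\ker\Delta_0=Q_0$ and orthogonal to $Q_0$. In particular $\ker\Delta_\Psi=Q_\Psi$.

**Step 4: the form $\sigma_0$.** Let $I=\{(x,\tau,[\ell]):\ell\in V_{x,\tau}\}$, a projective bundle over $M$. The general fibre of $I\to\mathbb P(V)$ is $C_\ell$. Let $\Omega$ be a volume form on $\mathbb P(V)$. Then $\omega\wedge\Omega$ pulls back to a smooth nonnegative top-degree form on $I$. It is positive where $d\ell\ne0$ on $T_xS$, which is a dense subset of every fibre of $I\to M$.

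With $e_1,\dots,e_n$ the standard basis of $\mathbb C^n$, the formula
$$\langle\kappa,\sigma_0\rangle=\int_I\sum_{i=1}^n\frac{\kappa_{x,\tau}(\ell\otimes e_i)}{|\ell|^2}\,\omega\wedge\Omega$$
therefore defines a smooth positive definite form $\sigma_0$ on $K_0$. For $\kappa=P_0g$, integrate first along the curves $C_\ell$. Each term gives a multiple of $\int_{C_\ell}i\partial\bar\partial\,g(\ell\otimes e_i)=0$. Thus $P_0^*\sigma_0=0$.

**Step 5: correction.** The section $P_\Psi^*\sigma_0$ is orthogonal to $Q_\Psi=\ker\Delta_\Psi$, and tends to zero in $C^\infty$ as $\Psi\to\Psi_0$. Solve $\Delta_\Psi g_\Psi=P_\Psi^*\sigma_0$ with $g_\Psi\perp Q_\Psi$. By (5.1) and Sobolev embedding, $g_\Psi\to0$ in $C^2$. So
$$\sigma_\Psi=\sigma_0-P_\Psi g_\Psi$$
is positive definite for $\Psi$ near $\Psi_0$, and $P_\Psi^*\sigma_\Psi=0$. By Step 1 this proves the theorem. ∎

## 6. Symmetric powers on the plane

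**Theorem 6.1.** *For every $k$ there is a stable ample rank two bundle $E$ on $\mathbb P^2$ such that $E^*$ has no nonzero psh form of degree at most $k$.*

The idea is to degenerate $E$ so that a limiting form must vanish along a section of the projectivization. A polynomial of bounded degree then vanishes to a definite order, and we arrange that this order is too large.

Let $Y=\mathbb P^2\times\mathbb P^1$, with hyperplane classes $H$ and $h$. Let $[w_0:w_1]$ be coordinates on $\mathbb P^1$, and put $\Sigma=\{w_1=0\}$. A *configuration* is a finite set $Z=\{(p_i,[q_i])\}\subset Y$ with the $p_i$ distinct. Let $Y_Z$ be the blow-up of $Z$, $R$ the total exceptional divisor, and $\tilde\Sigma$ the strict transform of $\Sigma$. Put
$$\xi_a=aH+h-R.$$

**Lemma 6.2.** *There is a configuration $Z_0$ of twelve points such that $\xi_2-t\tilde\Sigma$ is not pseudoeffective for any $t>0$. Four of the points form a transverse intersection of two conics in $\Sigma$. The other eight lie off $\Sigma$ and have distinct images in $\mathbb P^1$.*

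*Proof.* Take a general pencil in $|2H+h|$. Its base curve $\Gamma$ is smooth and connected, and has genus three by adjunction. It meets $\Sigma$ transversally in the four base points of a pencil of conics. Also $(2H+h)\cdot\Gamma=12$. Add eight very general points of $\Gamma$ to these four to obtain $Z_0$. Then the degree zero line bundle $\mathcal O_\Gamma(2H+h)(-Z_0)$ is not torsion.

Suppose $\xi_2-t\tilde\Sigma$ is pseudoeffective. Decreasing $t$, we may assume it rational. The class remains pseudoeffective on the strict transform $S$ of a very general member of the pencil. This is a smooth simply connected surface.

On $S$, the class $\xi_2$ is represented by the strict transform $\tilde\Gamma$. This curve has $\tilde\Gamma^2=0$ and non-torsion normal bundle. The divisor $B=\tilde\Sigma|_S$ is nonzero, effective and disjoint from $\tilde\Gamma$.

Take the Zariski decomposition $\tilde\Gamma-tB=P+N'$ into $\mathbb Q$-divisors. Since $\tilde\Gamma$ is nef, $P\cdot\tilde\Gamma=N'\cdot\tilde\Gamma=0$. The Hodge index theorem gives $P\equiv s\tilde\Gamma$, so
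$$(1-s)\tilde\Gamma\equiv tB+N',\qquad s<1.$$
The support of $N'$ is negative definite, so it does not contain $\tilde\Gamma$ and is therefore disjoint from it. Numerical and $\mathbb Q$-linear equivalence agree on $S$. Restricting the last relation to $\tilde\Gamma$ shows that its normal bundle is torsion, a contradiction. ∎

**Lemma 6.3.** *For every $k$ there are an integer $b>0$ and a configuration $Z$ of $3b^2$ points such that, with $a=b+1$:*

1. *$\xi_a|_{\tilde\Sigma}$ is not pseudoeffective;*
2. *$\xi_a-\frac1k\tilde\Sigma$ is not pseudoeffective;*
3. *each plane $\mathbb P^2\times\{q\}$ contains fewer than half of the points.*

*Proof.* The pseudoeffective cone is closed. So for some $\epsilon>0$, the class $\xi_2+\epsilon H-\frac1k\tilde\Sigma$ is not pseudoeffective on $Y_{Z_0}$. Choose an integer $m\ge\max(4,3/\epsilon)$, and put
$$D=2m,\qquad b=D+2,\qquad a=D+3.$$

Let $\phi:\mathbb P^2\to\mathbb P^2$ be a morphism given by forms of degree $m$ and unbranched over the projection of $Z_0$. Put $Z_1=(\phi\times\mathrm{id})^{-1}Z_0$. It has $D^2$ points on $\Sigma$ and $2D^2$ points off $\Sigma$.

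Under the finite map $Y_{Z_1}\to Y_{Z_0}$, the class above pulls back to $\xi_{D+\epsilon m}-\frac1k\tilde\Sigma$. Pushforward preserves pseudoeffectivity, so this class is not pseudoeffective. As $\epsilon m\ge3$, (2) holds for $Z_1$. By pushing forward again, it holds for every configuration containing $Z_1$.

The set $Z_1\cap\Sigma$ is a transverse intersection of two curves of degree $D$. Add a general quartic to each curve, and enlarge $Z_1\cap\Sigma$ to the resulting $(D+4)^2$ intersection points. Then $(D+4)H-R$ is base point free on $\tilde\Sigma$. Its intersection number with $\xi_a|_{\tilde\Sigma}$ is
$$(D+3)(D+4)-(D+4)^2<0,$$
which gives (1).

Finally add $4D-4$ general points. The total is $2D^2+(D+4)^2+4D-4=3b^2$. Since $D\ge8$, we have $(D+4)^2<\frac32b^2$. Every other plane $\mathbb P^2\times\{q\}$ contains at most $m^2$ points. This gives (3). ∎

*Proof of Theorem 6.1.* **Step 1: a family of sheaves.** Take $Z,a,b$ from Lemma 6.3. Regard each $q_i$ as a linear form on $\mathbb C^2$, and define
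$$\mathcal E=\{s\in\mathcal O_{\mathbb P^2}^{\oplus2}:q_i(s(p_i))=0\text{ for all }i\}.$$
This torsion-free sheaf has $c_1=0$ and $c_2=3b^2$.

A rank one subsheaf has degree at most zero. If its degree is zero, it lies in $\mathcal I\cdot s$ for a constant vector $s$, where $\mathcal I$ is the ideal of the points $p_i$ with $q_i(s)\ne0$. By (3) these are more than half of the points. So $\mathcal E$ is Gieseker stable.

Three forms of degree $2b$ without common zero define a bundle
$$\mathcal G=\operatorname{coker}\big(\mathcal O(-3b)\to\mathcal O(-b)^{\oplus3}\big).$$
It also has $c_1=0$ and $c_2=3b^2$. It is stable because $H^0(\mathcal G)=0$. The twist $\mathcal G(a)$ is a quotient of $\mathcal O(1)^{\oplus3}$, hence ample.

The moduli space of semistable sheaves on $\mathbb P^2$ with fixed rank and Chern classes is irreducible [LP, Ch. 17]. Its stable part is the quotient of an open subset of a Quot scheme by a free action of a projective linear group [HL, §4.3]. That open subset is therefore irreducible, and it carries a universal flat family. The members that are locally free with ample $a$-th twist form a nonempty Zariski open set.

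Taking a curve through $\mathcal E$, we obtain a flat family $\mathcal F$ over a disc $\mathbb D$, with $\mathcal F_0=\mathcal E(a)$ and with $\mathcal F_t$ a stable ample vector bundle for $t\ne0$. The sheaf $\mathcal F$ is locally free away from the points $(p_i,0)$.

Suppose the theorem fails. Then for some $j\le k$ there are nonzero psh forms $u_\nu$ of degree $j$ on $\mathcal F_{t_\nu}^*$, with $0\ne t_\nu\to0$.

**Step 2: a nonzero limit.** Near $p_i$, choose coordinates $z=(x,y)$ and a frame $e_0,e_1$ of $\mathcal O(a)^{\oplus 2}$ in which $\mathcal F_0$ is generated by $xe_0,ye_0,e_1$. These generators have the single relation $(y,-x,0)$. By flatness, this presentation lifts to
$$0\to\mathcal O\xrightarrow{\,f\,}\mathcal O^{\oplus3}\to\mathcal F\to0$$
near $\bar B_i\times\mathbb D$, for small disjoint balls $B_i$ about the $p_i$ and after shrinking $\mathbb D$. Thus
$$\mathcal F_t^*|_{B_i}=\{(z,\eta)\in B_i\times\mathbb C^3:f(z,t)\cdot\eta=0\}\qquad(t\neq0).$$

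Choose a smooth metric on $\mathcal F^*$ away from the points $(p_i,0)$ that equals $|\eta|^2$ over each $\bar B_i$. Scale $u_\nu$ to have maximum $1$ on the unit sphere bundle.

For fixed $\eta$, the analytic set $\{z:f(z,t_\nu)\cdot\eta=0\}$ is cut out by one equation in two variables, so it has no isolated points. The function $u_\nu(\cdot,\eta)$ is psh on it. By the maximum principle, the maximum $1$ is attained over the compact set $\mathbb P^2\setminus\bigcup B_i$.

Lemma 2.1 now gives a *nonzero* psh form $u$ of degree $j$ on $\mathcal O(-a)^{\oplus2}$ over $\mathbb P^2\setminus\{p_i\}$. Near $p_i$, in the fibre coordinates $w_0',w_1'$ defined by $e_0,e_1$, it satisfies
$$u\le\big(|xw_0'|^2+|yw_0'|^2+|w_1'|^2\big)^j.\tag{6.1}$$

**Step 3: the contradiction.** By (6.1), the psh function $\frac1{2j}\log u$ extends across the fibres over the $p_i$. It defines a closed positive current on $Y$ in the class $aH+h$. Again by (6.1), its Lelong number is at least one at every point of $Z$. Pulling back to $Y_Z$ and subtracting $[R]$ gives a closed positive current $T$ in the class $\xi_a$.

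If $u$ were not identically zero on $\{w_1=0\}$, then $T$ would restrict to a closed positive current on $\tilde\Sigma$. This contradicts Lemma 6.3(1). So $u$ vanishes on $\{w_1=0\}$.

On each fibre, $u$ is a nonnegative polynomial, so it vanishes there to order at least two. Its coefficients are locally bounded. Hence $u\le C|w_1|^2$ locally, away from the $p_i$. The generic Lelong number of $T$ along $\tilde\Sigma$ is therefore at least $1/j\ge1/k$. So $T-\frac1k[\tilde\Sigma]$ is positive, contradicting Lemma 6.3(2). ∎

## 7. Arbitrary manifolds and parabolic bundles

**Lemma 7.1.** *Let $E$ be an ample rank two bundle on a plane $\Pi\subset\mathbb P^n$, where $n\ge3$. For every $r\ge\max(n,4)$ there is an ample bundle $\tilde E$ of rank $r$ on $\mathbb P^n$ with a surjection $\tilde E|_\Pi\to E$.*

*Proof.* View $E$ as a sheaf on $\mathbb P^n$ and choose a presentation
$$\mathcal O(-e')^{M'}\xrightarrow{\ \psi\ }\mathcal O(-e)^M\to E\to0$$
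with $M'\ge M\ge r+n$. Put $p=M-r$.

By Lemma 5.1, some map $\mathcal O(-d_0)^p\to\mathcal O^{M'}$ has an ample vector bundle as cokernel. An ample bundle stays ample after a small negative $\mathbb Q$-twist [La, §6.2]. So its pullback by an endomorphism of $\mathbb P^n$ of large degree stays ample after tensoring with $\mathcal O(-e')$. By openness, for a suitable $d>e'$ the general map
$$\theta:\mathcal O(-d)^p\to\mathcal O(-e')^{M'}$$
has an ample vector bundle $F$ as cokernel.

The rank of $\psi$ is $M$ off $\Pi$ and $M-2$ on $\Pi$. At a given point, the maps $\theta$ for which $\psi\theta$ is not injective have codimension $r+1>n$ in the first case and $r-1>2$ in the second. For general $\theta$, therefore, $\tilde E=\operatorname{coker}(\psi\theta)$ is a vector bundle of rank $r$. There is an exact sequence
$$F\to\tilde E\to E\to0.$$

Barton's criterion [La, §6.1] says that a bundle is ample if and only if there is $\delta>0$ with the following property: for every finite map $\gamma$ from a smooth projective curve, every quotient line bundle $Q$ of the pullback satisfies $\deg Q\ge\delta\deg\gamma^*\mathcal O(1)$.

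Let $Q$ be a quotient line bundle of $\gamma^*\tilde E$. If $\gamma^*F\to Q$ is nonzero, then $Q$ contains a quotient line bundle of $\gamma^*F$. Otherwise the curve maps into $\Pi$ and $Q$ is a quotient of $\gamma^*E$. The criterion holds for $F$ and $E$, so it holds for $\tilde E$. ∎

*Proof of Theorem C.* Take $E$ from Theorem 6.1. If $n=2$, put $\tilde E=E\oplus\mathcal O(1)^{r-2}$ and $\Pi=\mathbb P^2$. If $n\ge3$, take $\tilde E$ from Lemma 7.1.

Let $f:X'\to\mathbb P^n$ be any finite surjective morphism from a projective manifold. Suppose that $f^*S^j\tilde E$ has a Griffiths semipositive metric for some $1\le j\le k$. We obtain a continuous psh form $u$ of degree $j$ on $f^*\tilde E^*$, positive off the zero section. Consider its trace
$$(z,w)\mapsto\sum_{x\in f^{-1}(z)}u(x,w),$$
with preimages counted with multiplicity. It is continuous, and psh away from the branch locus, hence psh. Its restriction to $E^*\subset\tilde E^*|_\Pi$ is a nonzero psh form of degree $j$. This contradicts Theorem 6.1.

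The pullback of $\tilde E$ by a finite projection $X\to\mathbb P^n$ is ample, and by the above it has the required property. ∎

*Proof of Corollary D.* Take $E$ on $X$ from Theorem C with $k=1$. Let $A$ be very ample, let $m\ge2$, and let $D\in|A^m|$ be smooth. Let $q:X'\to X$ be the cyclic cover of degree $m$ branched along $D$. Then $q^*D=mD'$, with $\mathcal O(D')\cong q^*A$.

Give $E\otimes A^{-1}$ the parabolic structure along $D$ with trivial flag and weight $1/m$. The cover $q$ is a good Kawamata cover for it, and the corresponding equivariant bundle is
$$q^*(E\otimes A^{-1})\otimes\mathcal O(D').$$
As a holomorphic bundle this is $q^*E$, which is ample. So the parabolic bundle is ample. By [BP, §4], an admissible Griffiths positive metric on it would induce a Griffiths positive metric on $q^*E$. Theorem C excludes this. ∎
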